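\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\E}{\mathbb E}

\title[Optimal polynomial expanders]{Linear equations in numbers of small height and optimal polynomial expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A polynomial in $k$ variables takes at most $|A|^k$ values when its variables range over a finite set $A$. For every $k$ we give a polynomial which attains this bound, up to a constant factor, on every finite set of complex numbers. For example, $|\{a+a^{1400}b:a,b\in A\}|\gg|A|^2$. The main tool is a uniform bound for linear equations in algebraic numbers of small height.
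\end{abstract}

\maketitle

\section{Introduction}

One way to express the sum-product phenomenon is to exhibit an \emph{expander}, that is, a polynomial $f$ in $k$ variables for which the set
$$f(A,\dots,A):=\{f(a_1,\dots,a_k):a_1,\dots,a_k\in A\}$$
is much larger than $A$, whatever the finite set $A$ may be.\footnote{The sets $A$ and $B$ are always finite. We write $X\gg Y$, $Y\ll X$ or $Y=O(X)$ if $X\geq cY$ for a constant $c>0$. Subscripts show what the constant may depend on.} Its size cannot exceed $|A|^k$, and the known lower bounds fall well short of this.

The theory in two variables goes back to Elekes and R\'onyai \cite{ER}. Call a polynomial \emph{special} if it has the form $g(p(x)+q(y))$ or $g(p(x)q(y))$ with polynomials $g,p,q$. They proved that a real polynomial which is not special takes superlinearly many values on $A\times B$, where $A,B\subset\mathbb R$ and $|A|=|B|=n$. Raz, Sharir and Solymosi \cite{RSS} obtained the exponent $4/3$, and Solymosi and Zahl \cite{SZ} improved this to
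\begin{equation}\label{eq:SZ}
|f(A,B)|\gg_f n^{3/2}.
\end{equation}
Elekes conjectured that the exponent should be $2-\eps$; see the survey \cite{dZ}. Recent work has put such near-quadratic bounds in doubt. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} disproved the sum-product conjecture over $\mathbb R$ using number fields of large degree, and Pohoata \cite{Po} showed that Elekes' conjecture fails for $x+y+(x-y)^2$, even when $A=B$.

With more variables the gap is wider. Balog, Roche-Newton and Zhelezov \cite{BRZ} proved the six-variable bound
\begin{equation}\label{eq:BRZ}
|(A-A)(A-A)(A-A)|\geq|A|^{17/8-o(1)}
\end{equation}
for $A\subset\mathbb R$, and Rudnev \cite{Ru} reached the exponent $24/11-o(1)$ with the cross-ratio, a rational function of four variables. As far as we know, no polynomial in two variables has been shown to grow almost quadratically, and none in three variables to have an exponent above $2$. This leaves a basic question.

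\begin{question}\label{q}
Let $k\geq2$. Is there any polynomial $f$ in $k$ variables such that $|f(A,\dots,A)|\geq|A|^{k-o(1)}$ for all $A\subset\mathbb R$?
\end{question}

We show that there is, over $\mathbb C$ as well, and with no loss in the exponent.

\begin{theorem}\label{thm:two}
For every integer $N\geq1400$ and every $A\subset\mathbb C$,
$$|\{a+a^Nb:a,b\in A\}|\gg|A|^2.$$
\end{theorem}

\begin{theorem}\label{thm:many}
Let $k\geq2$ and $N\geq300k^4\log k$ be integers, and let
$$f(x,y_1,\dots,y_{k-1})=x+x^Ny_1+x^{2N}y_2+\dots+x^{(k-1)N}y_{k-1}.$$
Then $|f(A,\dots,A)|\gg_k|A|^k$ for every $A\subset\mathbb C$.
\end{theorem}

Geometric progressions show that no polynomial with fewer than $k$ monomials has this property. In two variables the choice of polynomial matters little. Every Elekes-R\'onyai expander becomes optimal once a variable is replaced by a high power.

\begin{theorem}\label{thm:general}
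Suppose that $F\in\mathbb C[x,y]$ is not special. If $N$ is sufficiently large in terms of $F$, then $f(x,y)=F(x^N,y)$ satisfies
$$|f(A,B)|+|f(B,A)|\gg_f n^2$$
for all $A,B\subset\mathbb C$ of size $n$. In particular, $|f(A,A)|\gg_f|A|^2$.
\end{theorem}

Our method does not bound $|f(A,B)|$ by itself when $A$ and $B$ are unrelated, so \eqref{eq:SZ} is not improved in that generality.

The same ideas apply to the set $KA^{(M)}$ of sums of $K$ products, each with $M$ factors from $A$. Garaev and Konyagin \cite{GK} recently proved that
\begin{equation}\label{eq:GK}
|KA^{(M)}|\gg_m|A|^m\qquad\text{for all }A\subset\mathbb C
\end{equation}
with $K=O(m^3\log m)$ and $M=\exp(O(m^2\log^2m))$. Geometric and arithmetic progressions show that $K\geq m$ and $M\geq m$ are necessary. We can reach the first limit exactly, or come close to both at once.

\begin{theorem}\label{thm:sums}
There is an absolute constant $C$ such that, for every integer $m\geq2$, the bound \eqref{eq:GK} holds in each of the following ranges:
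\begin{enumerate}
\item $K\geq m$ and $M\geq Cm^4$;
\item $K\geq Cm$ and $M\geq Cm\log m$.
\end{enumerate}
\end{theorem}

One case of our proof parallels the argument by which Roche-Newton and Zhelezov \cite{RZ}, building on Chang \cite{Ch} and Schwartz \cite{Sc}, bounded the multiplicative energy of a sum set. They pass to a multiplicatively structured subset. Its additive relations are then controlled by a bound for the number of nondegenerate solutions of a linear equation, a bound which does not depend on the coefficients. In \cite{RZ} the subset lies in a group of small rank. It is found with the Balog-Szemer\'edi-Gowers and Freiman theorems, whose losses rule out sharp exponents.

We measure multiplicative structure by the Weil height $h$ instead, and pass to the half of $A$ of smallest height. This costs only a factor of two. If that half is close in height to the roots of unity, the following result plays the part of the Subspace Theorem. A solution of a linear equation is \emph{nondegenerate} if no proper non-empty subsum vanishes.

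\begin{theorem}\label{thm:small}
Let $s\geq2$, let $a_1,\dots,a_s\in\Qb^*$, and put $\delta_s=1/(24s^3)$. Up to scaling, the equation
\begin{equation}\label{eq:linear}
a_1z_1+\dots+a_sz_s=0,\qquad z_i\in\Qb^*,\quad h(z_i)\leq\delta_s,
\end{equation}
has $O_s(1)$ nondegenerate solutions.
\end{theorem}

With a smaller threshold, this follows from work of Bombieri and Zannier \cite{BZ} and Schmidt \cite{Schm}; see also \cite{AV}. We give a short proof because we want $\delta_s$ to be polynomial in $1/s$.

If the lower half of $A$ does not have small height, then for $x$ in the upper half the number $x^N$ has much greater height than anything in the lower half. It can therefore serve as the base of a digit expansion. For positive integers, with size in place of height, this is the known argument giving $|AA+A|\geq|A|^2$, an inequality which is false for real sets \cite{RRSS}. We show in addition that expansions in different bases seldom agree, so that the variable $x$ is not wasted.

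Section 2 contains the proof of Theorem \ref{thm:small} and a related estimate for iterated sum sets. Theorems \ref{thm:two}--\ref{thm:sums} are proved in section 3.

\section{Additive relations among numbers of small height}

\subsection{Heights}

We refer to \cite[Chapter 1]{BG} for the basic facts. Let $L$ be a number field. For a place $v$ of $L$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute value of $\mathbb Q$, and put $n_v=[L_v:\mathbb Q_v]/[L:\mathbb Q]$. The product formula states that $\sum_vn_v\log|z|_v=0$ for $z\in L^*$. The height
$$h(z)=\sum_vn_v\log^+|z|_v$$
is independent of $L$. For non-zero $z,w$ and $e\in\mathbb Z$ we have $h(z^e)=|e|h(z)$ and $h(zw)\leq h(z)+h(w)$. A weighted sum over the archimedean places is the same as an average over the embeddings $\sigma:L\to\mathbb C$, which we denote by $\E_\sigma$.

The \emph{length} of a polynomial is the sum of the absolute values of its coefficients. The next two lemmas are standard.

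\begin{lemma}\label{lem:root}
\textup{(a)} Let $P_0,\dots,P_e\in\mathbb Z[Z_1,\dots,Z_s]$ have length at most $\Lambda$ and degree at most $D$ in each variable. Let $z\in\Qb^s$ be a point at which they do not all vanish. If $\sum_iP_i(z)\zeta^i=0$, then
$$h(\zeta)\leq D\big(h(z_1)+\dots+h(z_s)\big)+\log(2\Lambda).$$

\textup{(b)} Let $G_1,G_2\in\Qb[u,u']$ have degree at most $d$ and coefficients of height at most $H$. If $(x,x')$ is an isolated common zero, then $h(x)\ll_dH+1$.
\end{lemma}

\begin{proof}
(a) We may assume that $P_e(z)\neq0$. At an archimedean place, Cauchy's bound for the roots of a polynomial gives
$$|P_e(z)|_v\max(1,|\zeta|_v)\leq2\max_i|P_i(z)|_v\leq2\Lambda\prod_j\max(1,|z_j|_v)^D.$$
At the other places this holds without the factors $2$ and $\Lambda$. Take logarithms and apply the product formula.

(b) The greatest common divisor of $G_1$ and $G_2$ does not vanish at an isolated common zero. Divide by it, and scale each quotient so that one coefficient equals $1$. By Gelfond's inequality for the heights of factors \cite[Section 1.6]{BG}, the new coefficients have height $O_d(H+1)$. The quotients are coprime and vanish at $(x,x')$. Their resultant with respect to $u'$ is thus a non-zero polynomial vanishing at $x$, and (a) applies.
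\end{proof}

\begin{lemma}\label{lem:spec}
For each finite $\mathcal C\subset\mathbb C$ there is a number $H$ with the following property. For every finite $S\subset\mathbb C$ there is a $\Qb$-algebra homomorphism $\phi:\Qb[\mathcal C\cup S]\to\Qb$ which is injective on $S$ and satisfies $h(\phi(\gamma))\leq H$ for all $\gamma\in\mathcal C$.
\end{lemma}

\begin{proof}
By Noether normalisation, $\Qb[\mathcal C]$ is integral over a polynomial ring $\Qb[t_1,\dots,t_e]$. Let $R$ be the $\Qb$-algebra generated by $\mathcal C$, $S$ and the inverses of the non-zero elements of $S-S$. The map $\operatorname{Spec}R\to\mathbb A^e$ is dominant, so its image contains a non-empty Zariski open set. Hence some homomorphism $\phi:R\to\Qb$ sends every $t_i$ to a root of unity. It is injective on $S$. Each $\gamma\in\mathcal C$ is a root of a fixed monic polynomial over $\Qb[t_1,\dots,t_e]$. The images of its coefficients have height bounded independently of $S$, and so does $\phi(\gamma)$, by Lemma \ref{lem:root}(a).
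\end{proof}

Applying $\phi$ cannot increase the number of values taken by a polynomial. This reduces all of our theorems to sets of algebraic numbers. Any given non-zero element can be kept non-zero by including it and $0$ in $S$.

\subsection{Proof of Theorem \ref{thm:small}}

The proof rests on the fact that many distinct numbers of small height are spread evenly around the unit circle in a typical embedding. This is a form of Bilu's equidistribution theorem \cite{Bi}, and we use the energy method for it, as in \cite{FRL}.

Fix $0<\tau\leq1/2$. For $w\in\mathbb C^*$ put
$$\ell(w)=\big|\log|w|\big|,\qquad\widetilde w=e^{-\tau-\ell(w)}\frac{w}{|w|}.$$
Then $|\widetilde w|<1$. Since $e^u-e^{-u}\leq3u$ for $0\leq u\leq1$,
\begin{equation}\label{eq:close}
|w-\widetilde w|\leq3(\tau+\ell(w))\qquad\text{whenever }\tau+\ell(w)\leq1.
\end{equation}
Also, for $z\in L^*$,
\begin{equation}\label{eq:ell}
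\E_\sigma\,\ell(\sigma z)\leq h(z)+h(1/z)=2h(z).
\end{equation}

\begin{lemma}\label{lem:equi}
Let $w_1,\dots,w_R\in L^*$ be distinct and of height at most $\eta$. Let $p_1,\dots,p_R\in[0,\beta]$ have sum $1$. Then
$$\E_\sigma\Big|\sum_tp_t\,\widetilde{\sigma w_t}\Big|^2\leq2\eta+\tau+\beta\log(1/\tau).$$
\end{lemma}

\begin{proof}
Let $w,w'\in\mathbb C^*$, $\theta=\arg(w/w')$ and $u=\ell(w)+\ell(w')+2\tau$. Then
$$\frac{|w-w'|^2}{|ww'|}=2\cosh\log|w/w'|-2\cos\theta\leq2\cosh u-2\cos\theta=e^u\big|1-\widetilde w\,\overline{\widetilde{w'}}\big|^2,$$
and so
$$\log|w-w'|\leq\log^+|w|+\log^+|w'|+\tau+\log\big|1-\widetilde w\,\overline{\widetilde{w'}}\big|.$$
At a non-archimedean place the same inequality holds without the last two terms. Write $\omega_t=\widetilde{\sigma w_t}$. For $t\neq t'$, the product formula for $w_t-w_{t'}$ gives
$$-\E_\sigma\log|1-\omega_t\overline{\omega_{t'}}|\leq2\eta+\tau.$$
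For $t=t'$ the left side is at most $-\log(1-e^{-2\tau})\leq\log(1/\tau)$. Multiply by $p_tp_{t'}$ and sum. The lemma follows because $\sum_tp_t^2\leq\beta$ and
$$-\sum_{t,t'}p_tp_{t'}\log|1-\omega_t\overline{\omega_{t'}}|=\sum_{q\geq1}\frac1q\Big|\sum_tp_t\omega_t^q\Big|^2\geq\Big|\sum_tp_t\omega_t\Big|^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Put $\delta=\tau=\delta_s$ and $R=\delta^{-2}$. Call a family of solutions of \eqref{eq:linear} \emph{separated} if, for all $i\neq j$, no two of its members have the same ratio $z_i/z_j$.

\textbf{Step 1.} We claim that there is no separated family of size $R$. Suppose that $z^{(1)},\dots,z^{(R)}$ is one, and let $L$ contain all the numbers involved. For $i\neq j$, let $\mu_{ij}(\sigma)$ be the average over $t$ of $\widetilde w$, where $w=\sigma(z_i^{(t)}/z_j^{(t)})$. These ratios have height at most $2\delta$, so Lemma \ref{lem:equi} gives $\E_\sigma|\mu_{ij}|^2\leq6\delta$.

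Fix $\sigma$, choose $j$ with $|\sigma a_j|$ maximal, and put $b_i=\sigma(a_i/a_j)$, so that $|b_i|\leq1$. For each $t$, the numbers $w_i=\sigma(z_i^{(t)}/z_j^{(t)})$ satisfy $1+\sum_{i\neq j}b_iw_i=0$. Writing $U_t=\tau+\sum_{i=1}^s\ell(\sigma z_i^{(t)})$, we obtain
$$\Big|1+\sum_{i\neq j}b_i\widetilde{w_i}\Big|\leq3sU_t.$$
Indeed, if $U_t\leq1$ this follows from \eqref{eq:close}, and otherwise it holds because the left side is at most $s$. Averaging over $t$ and using the Cauchy-Schwarz inequality,
$$1\leq\Big(s\sum_{i\neq i'}|\mu_{ii'}(\sigma)|^2\Big)^{1/2}+\frac{3s}{R}\sum_tU_t.$$
Now average over $\sigma$. By \eqref{eq:ell} we have $\E_\sigma U_t\leq3s\delta$, and therefore
$$1\leq(6s^3\delta)^{1/2}+9s^2\delta=\frac12+\frac{3}{8s}<1.$$
This proves the claim.

\textbf{Step 2.} We use induction on $s$, the case $s=2$ being clear. Let $s\geq3$ and take a maximal separated family. Every solution shares a ratio with one of its members, and so satisfies one of at most $s^2R$ relations $z_i=\gamma z_j$. Substituting this relation merges two terms of \eqref{eq:linear}. For a nondegenerate solution the new coefficient $a_j+\gamma a_i$ is non-zero, and we obtain a nondegenerate solution of an equation in $s-1$ unknowns, which determines the original one. As $\delta_s\leq\delta_{s-1}$, the induction is complete.
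\end{proof}

Degenerate solutions are easily accounted for.

\begin{cor}\label{cor:count}
Let $B\subset\Qb^*$ consist of numbers of height at most $\delta_{2r+1}$. Let $a_1,\dots,a_{2r}\in\Qb^*$ and $a_0\in\Qb$. The number of solutions of
$$a_0+a_1y_1+\dots+a_{2r}y_{2r}=0,\qquad y_i\in B,$$
is $O_r(|B|^r)$ if $a_0=0$, and $O_r(|B|^{r-1})$ if $a_0\neq0$.
\end{cor}

\begin{proof}
Regard a non-zero $a_0$ as the term $a_0\cdot1$, noting that $h(1)=0$. Given a solution, partition the terms into minimal vanishing subsums. There are $O_r(1)$ possible partitions, and each block has at least two terms. By Theorem \ref{thm:small}, there are $O_r(1)$ choices for the unknowns in the block containing $a_0$, and $O_r(|B|)$ choices in any other block. The number of other blocks is at most $r$ if $a_0=0$, and at most $r-1$ if $a_0\neq0$.
\end{proof}

\subsection{Iterated sum sets}

Corollary \ref{cor:count} and the Cauchy-Schwarz inequality show that the $j$-fold sum set satisfies $|jB|\gg_j|B|^j$ when the heights are at most $\delta_{2j+1}$. For the second part of Theorem \ref{thm:sums}, and only there, we need to allow heights of order $1/j$.

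\begin{lemma}\label{lem:iterated}
There is an absolute constant $0<c<1$ such that, if $j\geq1$ and all elements of $B\subset\Qb^*$ have height at most $c/j$, then $|jB|\gg_j|B|^{cj}$.
\end{lemma}

\begin{proof}
Let $c$ be small. We may assume that $cj>1$ and that $n=|B|$ is large in terms of $j$. The notation $o(1)$ refers to $n\to\infty$ with $j$ fixed. Suppose that $|jB|\leq n^{cj}$. Then there is a set $\Sigma\subset B^j$ of at least $n^{(1-c)j}$ tuples which all have the same sum.

\textbf{Step 1.} We first make $\Sigma$ regular by a standard pruning. For $I\subset[j]=\{1,\dots,j\}$, an \emph{$I$-fibre} is a non-empty fibre of the projection to the coordinates in $I$. By pigeonholing, there are powers of two $d_I$ and a set $\Sigma_1\subset\Sigma$ of size at least $|\Sigma|/Q$, where $Q=n^{o(1)}$, such that every $I$-fibre of $\Sigma$ meeting $\Sigma_1$ has size in $(d_I/2,d_I]$. There are at most $2|\Sigma|/d_I$ such fibres. Repeatedly delete from $\Sigma_1$ any $I$-fibre, for any $I$, with fewer than $d_I/(2^{j+2}Q)$ remaining elements. At most half of $\Sigma_1$ is lost, so a non-empty set $\Sigma'$ remains.

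Put $e(I)=\log_nd_I$. Every $I$-fibre of $\Sigma'$ has size $n^{e(I)+o(1)}$, and
$$e(\emptyset)\geq(1-c)j,\qquad e([j])=0,\qquad e(I)-e(I\cup\{i\})\leq1+o(1).$$

\textbf{Step 2.} Choose $S\subset[j]$ to maximise $e(S)+|S|/2$. Comparing with the empty set and using $e(S)\leq j-|S|+o(1)$, we find that
\begin{equation}\label{eq:S}
|S|\leq2cj+o(1),\qquad e(S)\geq(1-2c)j-o(1).
\end{equation}
Let $J$ be disjoint from $S$. Add the elements of $J$ to $S$ in increasing order, and call $i$ \emph{free in $J$} if adding it decreases $e$ by at least $1/4$. Let $J^*$ be the set of the other elements of $J$. By the choice of $S$,
$$|J|/2\leq e(S)-e(S\cup J)\leq|J|-\tfrac34|J^*|+o(1),$$
and so $|J^*|\leq\frac34|J|$. Put $J_0=[j]\setminus S$ and $J_{t+1}=J_t^*$. The second inequality above, with $J=J_0$, together with \eqref{eq:S} gives $|J_1|\leq3cj$.

\textbf{Step 3.} Let $y$ be a uniformly random element of a fixed $S$-fibre of $\Sigma'$. Independently, let $\sigma$ be a uniformly random embedding of $\mathbb Q(B)$. Take $\tau=c/j$ and $u_i=\widetilde{\sigma y_i}$. For $i\in J_t\setminus J_{t+1}$, let $\mu_i$ be the conditional expectation of $u_i$ given $\sigma$ and the $y_{i'}$ with $i'\in J_t$ and $i'<i$. Since $i$ is free in $J_t$, each value of $y_i$ has conditional probability at most $n^{-1/4+o(1)}$. Lemma \ref{lem:equi} therefore gives $\E|\mu_i|^2\leq4c/j$.

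For fixed $\sigma$, the sum $Z_t=\sum_{i\in J_t\setminus J_{t+1}}(u_i-\mu_i)$ is a sum of bounded martingale differences. In particular $\E|Z_t|^2\leq|J_t|$. Hence $\sum_{i\in J_0}u_i=Z_0+W$, where
$$(\E|W|^2)^{1/2}\leq j\sqrt{4c/j}+\sum_{t\geq1}|J_t|^{1/2}\ll\sqrt{cj}.$$
By \eqref{eq:ell} we have $\E|u_i|^2\geq1-6c/j$. Since $|J_0\setminus J_1|\geq(1-6c)j$, orthogonality of the differences gives $\E|Z_0|^2\geq j/2$. Azuma's inequality gives $\E|Z_0|^4\ll j^2$.

Now take an independent copy $y'$ of $y$, keep the same $\sigma$, and define $Z_0'$ and $W'$ accordingly. We have $\sum_{i\in J_0}y_i=\sum_{i\in J_0}y_i'$. By \eqref{eq:ell} and Markov's inequality, outside an event of probability at most $6c$, both $\sum_i(\tau+\ell(\sigma y_i))$ and $\sum_i(\tau+\ell(\sigma y_i'))$ are at most $1$. In that case \eqref{eq:close} yields $|Z_0-Z_0'|\leq6+|W|+|W'|$. On the exceptional event we use the fourth moment and the Cauchy-Schwarz inequality. Altogether,
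$$j\leq2\,\E|Z_0|^2=\E|Z_0-Z_0'|^2\ll1+cj+\sqrt c\,j\ll\sqrt c\,j.$$
This is a contradiction if $c$ is small enough.
\end{proof}

\section{Optimal expander estimates}

\subsection{Proof of Theorems \ref{thm:two} and \ref{thm:many}}

Put $r=k-1$ and $\delta=\delta_{2k-1}$. We prove the conclusion of Theorem \ref{thm:many} for every integer
\begin{equation}\label{eq:N}
N>2k^2+\delta^{-1}\log(4\cdot k!).
\end{equation}
The right side is less than $300k^4\log k$, because $4\cdot k!\leq2k^k$. For $k=2$ it equals $8+648\log8<1400$. So both theorems will follow.

We may assume that $|A|\geq3$, discard $0$, and use Lemma \ref{lem:spec} to arrange that $A\subset\Qb^*$. Let $n=\lfloor|A|/2\rfloor$. Ordering $A$ by height, we find subsets $X,B\subset A$ of size $n$ and a number $T$ such that
$$h(y)\leq T\leq h(x)\qquad\text{for all }y\in B,\ x\in X.$$
For $x,x'\in X$, let $E(x,x')$ be the number of solutions of
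\begin{equation}\label{eq:collision}
x+\sum_{i=1}^rx^{iN}y_i=x'+\sum_{i=1}^r(x')^{iN}y_i',\qquad y,y'\in B^r.
\end{equation}
It is enough to show that
\begin{equation}\label{eq:goal}
E(x,x)\ll_kn^r,\qquad E(x,x')\ll_kn^{r-1}\quad(x\neq x').
\end{equation}
Indeed, the sum of all the $E(x,x')$ is then $O_k(n^k)$, and the Cauchy-Schwarz inequality gives $|f(X,B,\dots,B)|\gg_kn^{2k}/n^k$.

If $T\leq\delta$, then \eqref{eq:goal} is Corollary \ref{cor:count} with $a_0=x-x'$. Assume from now on that $T>\delta$.

\textbf{Step 1.} For fixed $x\in X$, the map $y\mapsto f(x,y)$ is injective on $B^r$. Otherwise $x^N$ is a root of a non-zero polynomial $\sum_i(y_i-y_i')Z^i$, and Lemma \ref{lem:root}(a) gives
\begin{equation}\label{eq:digits}
Nh(x)\leq2rT+\log4.
\end{equation}
Since $h(x)\geq T>\delta$, this contradicts \eqref{eq:N}. Thus $E(x,x)=n^r$.

\textbf{Step 2.} Let $x\neq x'$, where by symmetry $h(x)\geq h(x')$. Suppose that $E(x,x')>n^{r-1}$. By Step 1, distinct solutions of \eqref{eq:collision} have distinct $y'$. An affine hyperplane contains at most $n^{r-1}$ points of $B^r$. Hence there are $k$ solutions $(y_t,y_t')$, $1\leq t\leq k$, for which the vectors $y_t'$ are affinely independent. Consider the polynomial
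$$\Delta(Z)=\det\Big(x-x'+\sum_{i=1}^ry_{t,i}Z^i,\ \ y'_{t,1},\ \dots,\ y'_{t,r}\Big)_{1\leq t\leq k}.$$
Affine independence and $x\neq x'$ imply that $\Delta(0)\neq0$. At $Z=x^N$, equation \eqref{eq:collision} expresses the first column as a linear combination of the others, so $\Delta(x^N)=0$.

The coefficients of $\Delta$ are integer polynomials in the $2+2kr\leq2k^2$ quantities $x,x',y_{t,i},y'_{t,i}$. They have degree at most one in each and length at most $2\cdot k!$. All these quantities have height at most $h(x)$, so Lemma \ref{lem:root}(a) gives
$$Nh(x)\leq2k^2h(x)+\log(4\cdot k!).$$
As $h(x)>\delta$, this contradicts \eqref{eq:N}. Therefore $E(x,x')\leq n^{r-1}$, and \eqref{eq:goal} is proved. \qed

\subsection{Proof of Theorem \ref{thm:general}}

As in \cite{RSS}, we count solutions of $F(x,y)=F(x',y')$ by fixing two of the variables. Heights take the place of the incidence bound used there. The hypothesis on $F$ enters only through the following algebraic result of Tao \cite{Tao}.

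\begin{theorem}\label{thm:tao}
If $F\in\mathbb C[x,y]$ is not special, then the map
$$(x,x',y,y')\mapsto\big(F(x,y),F(x,y'),F(x',y),F(x',y')\big)$$
has Zariski dense image in $\mathbb C^4$. Equivalently, its Jacobian determinant is not identically zero.
\end{theorem}

Let $d=\deg F$. Apply Lemma \ref{lem:spec}, with $\mathcal C$ the set of coefficients of $F$, keeping the elements of $A\cup B$ distinct and one coefficient of this Jacobian non-zero. We may thus assume that $A,B\subset\Qb$, that $F$ satisfies the conclusion of Theorem \ref{thm:tao}, and that its coefficients are algebraic of height at most $H$. Here $H$ depends only on the original polynomial.

\textbf{Step 1.} Neither $F_x$ nor $F_y$ vanishes identically. Put
$$\kappa=\frac{F_{xy}}{F_xF_y},\qquad\lambda=yF_y.$$
We claim that neither $d\kappa\wedge dF$ nor $d\lambda\wedge dF$ vanishes identically. If the first does, then on a small product of discs $\kappa=\psi(F)$ for a holomorphic function $\psi$. Choose $\Psi$ with $\Psi'=\exp(-\int\psi)$. Then $(\Psi\circ F)_{xy}=0$, so $\Psi\circ F$ is a function of $x$ plus a function of $y$. The map in Theorem \ref{thm:tao} then sends an open set into the hypersurface $\Psi(z_1)+\Psi(z_4)=\Psi(z_2)+\Psi(z_3)$, which is impossible. If the second form vanishes, then locally $\lambda=\psi(F)$. Differentiating in $x$ gives $\kappa=\psi'(F)/\psi(F)$, and we are back in the first case.

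Let $\Omega\subset\mathbb C^2$ be the set where $yF_xF_y$ and both forms are non-zero. Its complement is a curve of degree $O_d(1)$.

\textbf{Step 2.} Compare the median heights of $A$ and $B$. After interchanging the sets if necessary, there is a $T$ such that at least $n/2$ elements of $A$ have height at least $T$, and at least $n/2$ elements of $B$ have height at most $T$. Put
$$X=\{a^N:a\in A,\ h(a)\geq T\},\qquad Y=\{b\in B:h(b)\leq T\},$$
and $P=(X\times Y)\cap\Omega$. Then $F(P)\subset f(A,B)$ and $|P|\geq n^2/(4N)-O_d(n)$. Call $(p,p')\in P^2$ a \emph{collision} if $F(p)=F(p')$. By the Cauchy-Schwarz inequality, it suffices to prove that there are $O_d(n^2)$ collisions.

Call a collision \emph{exceptional} if $\kappa(p)=\kappa(p')$, or if $j\lambda(p)+i\lambda(p')=0$ for some integers $(i,j)\neq(0,0)$ with $|i|,|j|\leq d$. In the latter case $j\neq0$, because $\lambda$ does not vanish on $\Omega$. So, given $p'$, one of the pairs $(F(p),\kappa(p))$ and $(F(p),\lambda(p))$ lies in a set of size $O_d(1)$. By the definition of $\Omega$, the point $p$ is an isolated solution of the corresponding two equations. B\'ezout's theorem leaves $O_d(1)$ choices for $p$. Hence there are $O_d(n^2)$ exceptional collisions.

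Now fix $x,x'\in X$. It remains to show that there are $O_d(1)$ non-exceptional collisions with $p=(x,y)$ and $p'=(x',y')$. These are zeros of
$$G(y,y')=F(x,y)-F(x',y').$$
If there are any, then $G$ is not the zero polynomial, since $F_y(p)\neq0$. Put $\delta=\delta_{2d+1}/d$.

\textbf{Step 3.} Suppose that $T\leq\delta$. The polynomial $G$ is a linear combination of the monomials $1,y,\dots,y^d,y',\dots,(y')^d$, whose values are non-zero and have height at most $\delta_{2d+1}$. Each collision gives a minimal vanishing subsum with at least two terms. By Theorem \ref{thm:small}, the ratio of two of its monomials has $O_d(1)$ possible values. Thus $(y,y')$ satisfies one of $O_d(1)$ equations $y^i(y')^j=\gamma$, where $\gamma\neq0$, $(i,j)\neq(0,0)$ and $|i|,|j|\leq d$. The Jacobian of $G$ and $y^i(y')^j$ at this point is
$$\frac{\gamma}{yy'}\big(j\lambda(p)+i\lambda(p')\big).$$
It is non-zero for a non-exceptional collision, so B\'ezout's theorem gives the required bound.

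\textbf{Step 4.} Suppose that $T>\delta$. We claim that $\rho=F_x(p)/F_x(p')$ is the same for all collisions with the given $x,x'$. If $(y_1,y_1')$ and $(y_2,y_2')$ gave different values, then the system
$$F(u,y_1)=F(u',y_1'),\qquad F(u,y_2)=F(u',y_2')$$
would have non-zero Jacobian at its solution $(u,u')=(x,x')$. This solution would be isolated, and Lemma \ref{lem:root}(b) would give
$$NT\leq h(x)\ll_dT+H+1.$$
As $T>\delta$, this is impossible once $N$ is large in terms of $d$ and $H$.

All the collisions in question are therefore common zeros of $G$ and the single polynomial $F_x(x,y)-\rho F_x(x',y')$. At a collision, the Jacobian of these two with respect to $(y,y')$ is
$$F_y(p')F_{xy}(p)-\rho F_y(p)F_{xy}(p')=F_x(p)F_y(p)F_y(p')\big(\kappa(p)-\kappa(p')\big).$$
This is non-zero unless the collision is exceptional. A last application of B\'ezout's theorem completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:sums}}

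After discarding $0$, dilating and applying Lemma \ref{lem:spec}, we may assume that $1\in A\subset\Qb^*$. Then $A^{(M)}$ increases with $M$, and $|KA^{(M)}|$ is non-decreasing in both parameters. Let $x$ be an element of $A$ of the greatest height, and put $T=h(x)$.

For the first part, if $T\leq\delta_{2m+1}$ then $|mA|\gg_m|A|^m$ by Corollary \ref{cor:count} and the Cauchy-Schwarz inequality. Otherwise let $N$ be the least integer exceeding $2m+\delta_{2m+1}^{-1}\log4$, so that $N=O(m^3)$. As in \eqref{eq:digits}, the $|A|^m$ sums $\sum_{i=0}^{m-1}x^{iN}a_i$ with $a_i\in A$ are distinct. They lie in $mA^{(mN)}$.

For the second part, let $c$ be as in Lemma \ref{lem:iterated} and put $k=\lceil m/c\rceil$. If $T\leq c/k$, then already $|kA|\gg_m|A|^m$. Otherwise put
$$j=\max\{1,\lfloor c/T\rfloor\},\qquad r=\lceil k/j\rceil.$$
Then $j\leq k\leq rj\leq2k$ and $1/T\ll j$. Moreover $|jA|\gg_m|A|^{cj}$, trivially if $j=1$ and by Lemma \ref{lem:iterated} otherwise. We now use the elements of $jA$ as digits.

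Suppose that two of the sums $\sum_{i=0}^{r-1}x^{iN}s_i$ with $s_i\in jA$ coincide. Then $x^N$ is a root of a polynomial $\sum_{i=0}^eb_iZ^i$, where $1\leq e<r$, $b_i\in jA-jA$ and $b_e\neq0$. At every place,
$$|x^N|_v\leq\eps_v\max_{1\leq i\leq e}|b_{e-i}/b_e|_v^{1/i},$$
where $\eps_v=2$ if $v$ is archimedean and $\eps_v=1$ otherwise. Consequently
$$\log^+|x^N|_v\leq\log\eps_v+\log^+|1/b_e|_v+\max_{1\leq i\leq e}\frac1i\log^+|b_{e-i}|_v.$$
Each $\log^+|b_i|_v$ is at most the sum of $\log^+|a|_v$ over the $2j$ elements $a\in A$ which make up $b_i$, plus $\log(2j)$ if $v$ is archimedean. Summing over the places and using $h(1/b_e)=h(b_e)$, we get
$$NT\leq\log2+2\log(2j)+2jT\Big(1+\sum_{i=1}^r\frac1i\Big).$$
Hence $N\ll j\log k$.

So, for a suitable $N=O(j\log k)$, all these sums are distinct. Their number is $|jA|^r\gg_m|A|^{ck}\geq|A|^m$, and they lie in $(rj)A^{(rN)}$. Since $rj=O(m)$ and $rN=O(m\log m)$, the theorem follows. \qed

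\end{document}
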